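\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}[section]

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\arccosh}{\operatorname{arccosh}}

\title{Tracy--Widom inequalities for longest increasing subsequences at every size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the distribution function of the longest increasing subsequence of a Poissonized random permutation lies between two consecutive values of the Tracy--Widom distribution function, after an explicit change of variable. This holds for every intensity and at every point, with no error term, and neither bound can be shifted. It is the analogue for Ulam's problem of the Zubkov--Serov inequalities for the binomial law.

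We deduce an analogue of Tusn\'ady's lemma. The length $L_N$ of the longest increasing subsequence of a uniform permutation of size $N$ can be coupled with a Tracy--Widom variable $\chi$ so that $|L_N-2\sqrt N-N^{1/6}\chi|\le C(1+N^{-1/6}\chi^2)$. We also show that $\EE L_N$ is within $5/2$ of $2\sqrt N+N^{1/6}\,\EE\chi$ for all $N$.

The proof is a maximum principle for a differential equation that comes from the Toda equation.
\end{abstract}

\noindent{\bf Keywords:} longest increasing subsequence, Tracy--Widom distribution, Toda equation, quantile coupling

\section{Introduction}

An increasing subsequence of a permutation is a set of entries that increase from left to right. Ulam's problem is to describe the maximal length $L_N$ of such a subsequence in a uniform permutation of size $N$. In the Poissonized version, the size is itself a Poisson variable (precise definitions are in Section~\ref{sec:def}).

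This problem has a long history, for which we refer to \cite{Romik}. Logan and Shepp \cite{LS} and Vershik and Kerov \cite{VK77} proved that $L_N\sim2\sqrt N$. Baik, Deift and Johansson \cite{BDJ} then showed that $N^{-1/6}(L_N-2\sqrt N)$ converges in law to the Tracy--Widom distribution. Finite-size corrections were studied by Baik and Jenkins \cite{BJ}, Forrester and Mays \cite{FM} and Bornemann \cite{Bornemann}. The last of these gives complete expansions near the mode, which for fixed $N$ rely on a hypothesis about complex zeros. Large deviations were obtained by Sepp\"al\"ainen \cite{Sep} and Deuschel and Zeitouni \cite{DZ}, and moderate deviations by L\"owe, Merkl and Rolles \cite{LM,LMR}.

These results are asymptotic, and each one covers its own range of deviations. The problem of finding inequalities at fixed size that reflect the Tracy--Widom limit, for random matrices and growth models, was put forward by Ledoux \cite{Ledoux}. Work in this direction has produced tail bounds with the right exponents \cite{LR}, and then with the right leading constants up to a factor $1\pm\eps$, for large enough sizes \cite{BBBK}. For the binomial law and its Gaussian limit, much more is known. Tusn\'ady's lemma \cite{BM,CP} couples a $\mathrm{Bin}(m,1/2)$ variable $B$ with a standard Gaussian $Z$ so that $|B-m/2-\sqrt m\,Z/2|\le1+Z^2/8$. The inequalities of Zubkov and Serov \cite{ZS}, which go back to Alfers and Dinges (see also \cite{Har}), place the binomial distribution function between two consecutive values of the Gaussian one, evaluated at the signed square root of the large deviation rate. We know of no earlier statement of either kind for increasing subsequences.

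\textbf{Contributions of this article:}
We solve the fixed-size problem for Poissonized permutations, in the form given by Zubkov and Serov. The Gaussian law is replaced by the Tracy--Widom law, and the square root of the rate by the power $2/3$ in the upper tail and $1/3$ in the lower tail (Theorem~\ref{thm:main}). This single pair of inequalities covers the Tracy--Widom window, the moderate deviations and the large deviations, and it contains no unspecified constant.

From it we derive a Tusn\'ady lemma with explicit constants for Poissonized permutations, and one with an absolute constant for uniform permutations. We also get explicit bounds on the tails and on the mean of $L_N$, for every $N$.

\textbf{Structure of the paper:}
Section~\ref{sec:def} contains the definitions and the statements. In Section~\ref{sec:toda} we recall the Toda equation for Gessel's determinants, turn it into an equation for a single determinant (Proposition~\ref{prop:master}), and collect some inequalities on the Tracy--Widom distribution. In Section~\ref{sec:proof} we insert the Tracy--Widom distribution into this equation and apply a maximum principle, which proves Theorem~\ref{thm:main}. Its consequences are derived in Section~\ref{sec:additional}, and the coupling for uniform permutations in Section~\ref{sec:uniform}.

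\section{Definitions and main results}\label{sec:def}

\begin{defn}
Let $L_N$ be the length of the longest increasing subsequence of a uniform permutation of $\{1,\dots,N\}$, with $L_0=0$. For $t>0$, let $L(t)$ be the same quantity for a permutation whose size is Poisson with mean $t^2$, and set $P_n(t)=\PP(L(t)\le n)$.

Let $q$ be the Hastings--McLeod function, i.e.\ the solution of $q''=sq+2q^3$ with $q\sim\Ai$ at $+\infty$. The (GUE) \emph{Tracy--Widom distribution function} is
\[F(s)=\exp\Big(-\int_s^\infty(s'-s)\,q(s')^2\,ds'\Big),\]
and $\chi$ denotes a random variable with this law.
\end{defn}

\begin{defn}
For $t>0$ and real $y\ge0$, the \emph{rate function} is
\[J(y,t)=\begin{cases}
2y\arccosh\frac{y}{2t}-2\sqrt{y^2-4t^2}&\text{if }y\ge2t,\\[2pt]
t^2-2yt+\frac34y^2+\frac12y^2\log\frac{2t}{y}&\text{if }y\le2t,
\end{cases}\]
with $J(0,t)=t^2$. Its \emph{signed root} is
\[S(y,t)=\begin{cases}
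\big(\frac34J(y,t)\big)^{2/3}&\text{if }y\ge2t,\\[2pt]
-\big(12J(y,t)\big)^{1/3}&\text{if }y\le2t.
\end{cases}\]
It is continuous and increasing in $y$, and $S(y,t)=t^{2/3}S(y/t,1)$. We denote its inverse by $\Psi_t(s)=\inf\{y\ge0:S(y,t)\ge s\}$.
\end{defn}

The function $J$ is the large deviation rate of $L(t)$ \cite{Sep,DZ}, and $S$ is chosen to match it with the tails $\exp(-\frac43s^{3/2})$ and $\exp(-\frac1{12}|s|^3)$ of $F$. For $y\ge2t$, $S$ is also Olver's variable for the Bessel function $J_y(2t)$.

We prove the following two theorems.

\begin{thm}\label{thm:main}
For every $t>0$ and every integer $n\ge0$,
\[F\big(S(n,t)\big)\ \le\ \PP\big(L(t)\le n\big)\ \le\ F\big(S(n+1,t)\big).\]
\end{thm}

\begin{thm}\label{thm:uniform}
There is an absolute constant $C$ such that, for every $N\ge1$, the variables $L_N$ and $\chi$ can be coupled so that almost surely
\[\big|L_N-2\sqrt N-N^{1/6}\chi\big|\le C\Big(1+\frac{\chi^2}{N^{1/6}}\Big).\]
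\end{thm}

Theorem~\ref{thm:main} says that $L(t)$ is a rounding of a function of $\chi$. This gives a Poissonized form of Theorem~\ref{thm:uniform} with explicit constants.

\begin{cor}\label{cor:coupling}
For every $t>0$, the variables $L(t)$ and $\chi$ can be coupled so that $|L(t)-\Psi_t(\chi)|\le1$. In this coupling,
\[-1\ \le\ L(t)-2t-t^{1/3}\chi\ \le\ 1+\frac{\chi^2}{8t^{1/3}}.\]
\end{cor}

\begin{cor}\label{cor:explicit}
For every $t>0$ and every integer $n\ge0$,
\[\PP(L(t)>n)\le\frac{e^{-J(n,t)}}{12\pi J(n,t)}\quad\text{if }n>2t,\qquad\quad\PP(L(t)<n)\le e^{-J(n,t)}\quad\text{if }n\le2t.\]
The same bounds, multiplied by $2$, hold for $L_N$ with $t=\sqrt N$. Moreover, for every $N\ge1$,
\[-\frac32\ \le\ \EE L_N-2\sqrt N-N^{1/6}\,\EE\chi\ \le\ 2+\frac{\EE\chi^2}{8N^{1/6}}.\]
\end{cor}

Numerically, $\EE\chi\approx-1.771$ and $\EE\chi^2\approx3.95$.

\begin{rem}
For each $n$, both arguments $n$ and $n+1$ in Theorem~\ref{thm:main} are optimal, see Section~\ref{sec:optimal}. The proof uses no limit theorem for $L(t)$ or $L_N$, so it gives in particular another proof of the convergence in law of \cite{BDJ}.
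\end{rem}

\begin{rem}
Near the mode and for large $t$, the expansions of \cite{BJ,Bornemann} are more precise than Theorem~\ref{thm:main}. The gain here is that the bounds are explicit and hold for all $n$ and $t$. We have not computed the constant in Theorem~\ref{thm:uniform}.
\end{rem}

\section{Increasing subsequences and the Toda equation}\label{sec:toda}

From now on, a dot denotes the operator $t\frac{d}{dt}$, and $T=4t^2$.

\subsection{Gessel's determinants as tau functions}

Let $I_m$ be the modified Bessel functions. Set $D_0=x_0=1$ and, for $n\ge1$,
\[D_n=\det\big(I_{i-i'}(2t)\big)_{1\le i,i'\le n},\qquad x_n=\frac1{D_n}\det\big(I_{i-i'+1}(2t)\big)_{1\le i,i'\le n}.\]
Up to sign, the $x_n$ are the reflection coefficients of the weight $e^{2t\cos\vartheta}$ on the unit circle. The first formula below is due to Gessel \cite{Gessel}. For the others, see \cite{PS,His,TW99,AvM}.

\begin{lem}[Classical]\label{lem:classical}
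We have $P_n(t)=e^{-t^2}D_n$. For $n\ge1$, the Toda equation
\begin{equation}\label{eq:toda}
\Big(t\frac d{dt}\Big)^2\log D_n=T\,\frac{D_{n+1}D_{n-1}}{D_n^2}=T(1-x_n^2)
\end{equation}
holds, together with
\begin{equation}\label{eq:dpii}
nx_n=t(1-x_n^2)(x_{n-1}+x_{n+1}),\qquad \dot x_n=t(1-x_n^2)(x_{n-1}-x_{n+1}).
\end{equation}
\end{lem}

\begin{lem}\label{lem:monotone}
For $t>0$ we have $1=x_0>x_1>x_2>\dots>0$.
\end{lem}

\begin{proof}
Write $I_m(2t)=\sum_ih_{i+m}h_i$ with $h_i=t^i/i!$ for $i\ge0$ and $h_i=0$ for $i<0$. The Cauchy--Binet and Jacobi--Trudi formulas express the numerator of $x_n$ as a sum of products of Schur functions at the exponential specialization. Hence $x_n>0$. By \eqref{eq:toda} we have $x_n<1$ for $n\ge1$, and $x_n\to0$ because $D_n\to e^{t^2}$.

Let $\rho_n=x_{n+1}/x_n$, so that $\rho_n+1/\rho_{n-1}=n/(t(1-x_n^2))$ by \eqref{eq:dpii}. Suppose that $\rho_n\ge\max(1,\rho_{n-1})$. Then $x_{n+1}\ge x_n$, so
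\[\rho_{n+1}+1/\rho_n>\rho_n+1/\rho_{n-1}\ge\rho_n+1/\rho_n,\]
and $\rho_{n+1}>\rho_n$. Since $\rho_0<1$, a first index with $\rho_n\ge1$ would therefore make the sequence $(x_n)$ nondecreasing from that index on. This contradicts $x_n\to0$.
\end{proof}

\subsection{The master equation}

For $n\ge0$, set
\[u_n=-t\frac d{dt}\log P_n,\qquad v_n=\dot u_n.\]
For a real function $U$ of $t$ such that $V=\dot U$ is positive, set
\begin{equation}\label{eq:GammaR}
\Gamma[U]=\frac{\dot V}{2V},\qquad R_n[U]=n^2+\frac{(2U-V)(T-V)}{V}.
\end{equation}
Equation \eqref{eq:master} below is the $\sigma$-form of the Painlev\'e equation found by Tracy and Widom \cite{TWBessel,TW99}. We derive it again because we need the sign information that comes with it.

\begin{prop}\label{prop:master}
For every $n\ge0$ we have $0<v_n\le T$, with $v_n<T$ if $n\ge1$, and
\begin{equation}\label{eq:master}
\big(\Gamma[u_n]-1\big)^2=R_n[u_n],\qquad 1\le\Gamma[u_n]\le n+1.
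\end{equation}
Moreover, $u_n\to0$ as $t\to0$, and $u_n=\frac12(2t-n)^2+o(1)$ as $t\to\infty$.
\end{prop}

\begin{proof}
For $n=0$ we have $u_0=2t^2$ and $v_0=T$, and everything is clear. Let $n\ge1$. By \eqref{eq:toda}, $v_n=Tx_n^2$. By \eqref{eq:dpii} and Lemma~\ref{lem:monotone},
\[\Gamma[u_n]-1=\frac{\dot x_n}{x_n}=n\,\frac{x_{n-1}-x_{n+1}}{x_{n-1}+x_{n+1}}\in(0,n).\]

Let $Y=(1-x_n^2)x_{n-1}x_{n+1}$. Equations \eqref{eq:dpii} give
\begin{align*}
\dot x_{n+1}&=-(n+1)x_{n+1}+2t(1-x_{n+1}^2)x_n,\\
\dot x_{n-1}&=(n-1)x_{n-1}-2t(1-x_{n-1}^2)x_n,
\end{align*}
the second one being trivial for $n=1$. Substituting, we find $\dot Y=-2Y+2x_n\dot x_n$. Thus $T(x_n^2-Y)$ and $2u_n$ have the same derivative. Both vanish at $t=0$, so $2u_n-v_n=-TY$. Finally, \eqref{eq:dpii} gives $n^2x_n^2-\dot x_n^2=T(1-x_n^2)Y$. Dividing by $x_n^2$ yields \eqref{eq:master}.

By Heine's formula, $2nt-t\frac d{dt}\log D_n$ is the mean of $\sum_i2t(1-\cos\vartheta_i)$ under the density on $[-\pi,\pi]^n$ proportional to
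\[\prod_{a<b}|e^{\mathrm i\vartheta_a}-e^{\mathrm i\vartheta_b}|^2\prod_ae^{2t\cos\vartheta_a}.\]
Put $\vartheta_a=\xi_a/\sqrt t$. By dominated convergence, this mean tends to that of $\sum_a\xi_a^2$ under the density proportional to $\prod_{a<b}(\xi_a-\xi_b)^2e^{-\sum\xi_a^2}$. By homogeneity, the latter is $n^2/2$. This gives the behaviour at infinity.
\end{proof}

\subsection{The Tracy--Widom distribution}

We use the following facts from \cite{HM,TWAiry,BBD}.
\begin{itemize}
\item We have $q>0$ and $q'<0$. At $+\infty$, $q\sim\Ai$ and $q'\sim\Ai'$. At $-\infty$, $q=\sqrt{-s/2}\,(1+O(|s|^{-3}))$ and $q'=O(|s|^{-1/2})$.
\item $F$ is the distribution function of the largest point of the Airy point process, whose intensity is $K(s)=\int_s^\infty\Ai^2$. In particular $F'(s)\le K(s)$ and $1-F(s)\le\int_s^\infty K$.
\end{itemize}
Introduce the positive functions of $s$
\[u=\frac{F'}F=\int_s^\infty q^2,\quad v=q^2,\quad w=q'^2,\quad g=-\frac{q'}q,\quad j=\frac uv,\quad\Theta=2gv,\]
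and also $\hat u=u-s^2/4$ and $\hat v=v+s/2$. The Painlev\'e equation gives
\begin{equation}\label{eq:HM}
\begin{gathered}
u'=-v,\qquad v'=-\Theta,\qquad\Theta^2=4vw,\\
w=g^2v=u+sv+v^2=\hat u+\hat v^2.
\end{gathered}
\end{equation}
As $s\to-\infty$, both $w$ and $\hat u$ are $O(|s|^{-1})$, and $\hat v=O(s^{-2})$.

\begin{lem}\label{lem:HM}
\begin{enumerate}
\item[(a)] On $\mathbb R$, $g$ is nondecreasing, $v^2\le u$, and $\Theta\le2gj\le1$.
\item[(b)] For $s\le0$, we have $\hat u>0$ and $w\le1/4$.
\item[(c)] For $s\ge0$, we have $g\ge10u$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $d=g'=g^2-s-2v=j-v$. Since $j'=2gj-1$ and $v'=-2gv$, we get
\[d'=2g(j+v)-1,\qquad d''=2d(j+v)+2g(d'-4gv).\]
At a critical point where $d\le0$ we thus have $d''<0$, so $d$ has no negative minimum. As $d\to0$ at $\pm\infty$, we get $d\ge0$. Hence $g$ is nondecreasing and $v\le j$. Then $v(s+a)\le v(s)e^{-2g(s)a}$ for $a\ge0$, and integrating gives $2gj\le1$.

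(b) We have $\hat u(0)>0$ and $\hat u(-\infty)=0$. At a critical point of $\hat u$ we have $\hat v=0$, so $\hat u=w>0$. Hence $\hat u>0$ on $(-\infty,0]$.

Next, $w'=-2\Theta\hat v$ is negative at $0$ and $w(-\infty)=0$. So the maximum of $w$ on $(-\infty,0]$ is reached at an interior point. There $\hat v=0$ and $0\ge w''=-2\Theta(\frac12-\Theta)$, so $\Theta\le\frac12$ and $w=g\Theta/2\le g(0)/4$. At $s=0$ we have $g^2=j+v\le2j\le1/g$, so $g(0)\le1$.

(c) By monotonicity it is enough to take $s=0$. The Wronskian $q'\Ai-q\Ai'$ has derivative $2q^3\Ai>0$ on $[0,\infty)$ and vanishes at $+\infty$. Hence $g(0)\ge-\Ai'(0)/\Ai(0)$. Also $K(0)=\Ai'(0)^2$ and $\int_0^\infty K=-\frac13\Ai(0)\Ai'(0)$. With $\Ai(0)=0.3550\ldots$ and $\Ai'(0)=-0.2588\ldots$, we obtain
\[g(0)>0.72,\qquad u(0)\le\frac{K(0)}{1-\int_0^\infty K}<0.07.\qedhere\]
\end{proof}

\section{Proof of the main inequalities}\label{sec:proof}

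In this section $n\ge1$ is fixed, and we write $z=2t/n$ and $p_0=(2n^2)^{1/3}$. We compare $u_{n-1}$ and $u_n$ with
\[U^S=-t\frac d{dt}\log F\big(S(n,t)\big).\]

\subsection{Changes of variable}

For a function $s$ of $t$ with $\dot s<0$, we set
\[p=-\dot s,\qquad\eps=\frac1p,\qquad k=\frac{\dot p}p,\qquad l=\frac{\ddot p}p=k^2+\dot k.\]
The functions $u,v,w,\dots$ are always evaluated at $s$. We will use two choices: $s=S=S(n,t)$, for which $U^S=pu$, and the auxiliary variable
\[s=\sigma=2p_0(1-\sqrt z),\qquad\text{for which}\quad p=p_0\sqrt z,\quad k=\tfrac12,\quad l=\tfrac14.\]

\begin{lem}\label{lem:S}
Take $s=S$. Then $p$ is positive and continuous, with $p=p_0$ at $z=1$, and $l>0$ for $z\ne1$.
\begin{enumerate}
\item[(a)] For $z<1$ we have $0<k\le\frac25$, $l\le2k$, and
\[sp^2=n^2-T,\qquad 2T\eps^3=1-2k\eps s.\]
\item[(b)] For $z>1$ we have $\frac12\le k\le\frac23$ and $\frac14ps^2=\frac12n^2(z-1)^2$.
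\end{enumerate}
In particular, for $z\ge1$ we have $p_0\sqrt z\le p\le p_0z^{2/3}$ and $S\le\sigma\le0$.
\end{lem}

\begin{proof}
We will use twice that the average of a monotone sequence, with weights proportional to $m_iX^i$ ($m_i>0$), is monotone in $X$ in the same direction.

(a) Here $\dot J=-2\sqrt{n^2-T}$, which gives $sp^2=n^2-T$. Differentiating gives $p^3-2ksp^2=2T$, which is the second identity. Put $X=1-z^2$ and $H=\sum_{i\ge0}\frac{3X^i}{2i+3}$. Then $s^{3/2}=\frac n2X^{3/2}H$, so $p=p_0H^{-1/3}$ and
\[k=\frac23\,\frac{(1-X)H'(X)}{H}=\frac1H\sum_{i\ge0}\frac2{2i+5}\cdot\frac{3X^i}{2i+3}.\]
Hence $0<k\le\frac25$ and $\dot k\ge0$, so $l>0$. Differentiating $p^3-2ksp^2=2T$ once more gives
\[2\eps s\,(2k-l)=2-5k+2\eps s\,k^2>0.\]

(b) Here $\dot J=\frac12n^2(z-1)^2$, which is the stated identity. Put $X=1-1/z$ and $\mu=\eps|s|=6J/(n^2(z-1)^2)$. The function $\mu$ is analytic for $|X|<1$ and vanishes at $X=0$. The logarithmic derivative of the identity is $k+2/\mu=2/X$. Since $\dot\mu=1-k\mu$ and $\dot X=1-X$, we get $(1-X)\mu'(X)=3-2\mu/X$. Therefore
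\[\mu=X\sum_{i\ge0}m_iX^i\quad\text{with}\quad m_i=\frac6{(i+1)(i+2)(i+3)},\]
and
\[k=\frac{2\sum_im_{i+1}X^i}{\sum_im_iX^i}=\frac{\sum_i\frac{2(i+1)}{i+4}\,m_iX^i}{\sum_im_iX^i}.\]
So $k$ increases from $\frac12$ at $X=0$ to $\frac23$ at $X=1$, and $l>0$. Finally $p^3=2n^2(z-1)^2/\mu^2$ tends to $p_0^3$ as $z\to1$. The last assertion follows by integrating the bounds on $k$.
\end{proof}

We now express \eqref{eq:GammaR} in these variables. For a function $U$ with $V=\dot U>0$, set
\[\widetilde V=\frac V{p^2},\qquad\Lambda=\frac{\dot V-2V}{p^3},\qquad W=\frac{V\,R_n[U]}{p^4}.\]
Then
\begin{equation}\label{eq:scaled}
\Gamma[U]-1=\frac{p\Lambda}{2\widetilde V},\qquad R_n[U]=\frac{p^2W}{\widetilde V}.
\end{equation}

If $U=pu$, then \eqref{eq:HM} gives
\begin{equation}\label{eq:V}
\widetilde V=v+k\eps u,\qquad\dot V=p^3\big(\Theta+3k\eps v+l\eps^2u\big).
\end{equation}
Since $VR_n[U]=(n^2-T)V+2TU-2UV+V^2$, we also get
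\begin{equation}\label{eq:Wright}
W=w+\big(\eps^2(n^2-T)-s\big)\widetilde V-\beta u-2(1-k)\eps uv-k(2-k)\eps^2u^2,
\end{equation}
where $\beta=1-2T\eps^3-k\eps s$. For $s=S$ and $z<1$, Lemma~\ref{lem:S}(a) shows that the second term vanishes and that $\beta=k\eps s\in[0,\frac12]$.

If instead $U=\frac12n^2(z-1)^2+\hat U$ with $\hat U=p\hat u$, then $V=n^2z(z-1)+\hat V$ with $\hat V=p^2(\hat v+k\eps\hat u)$. Expanding \eqref{eq:GammaR} gives $VR_n[U]=2\hat U(n^2z-\hat V)+\hat V^2$, that is,
\begin{equation}\label{eq:Wleft}
W=c\,\hat u+\hat v^2-2(1-k)\eps\hat u\hat v-k(2-k)\eps^2\hat u^2,\qquad c=\frac{2n^2z}{p^3}.
\end{equation}
By Lemma~\ref{lem:S}(b), $U^S$ has both forms when $z>1$, and then $c\le1$.

\subsection{The upper bound}

\begin{lem}\label{lem:sub}
Take $s=S$. For $z\ne1$ we have $\Gamma[U^S]>pg$ and $R_n[U^S]\le p^2g^2$.
\end{lem}

\begin{proof}
By \eqref{eq:V} and Lemmas~\ref{lem:HM}(a) and~\ref{lem:S},
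\[2V\big(\Gamma[U^S]-pg\big)=kp^2v(3-2gj)+lpu>0.\]
By \eqref{eq:scaled}, the second inequality reads $W\le w(1+k\eps j)$. For $z<1$, \eqref{eq:Wright} gives $W\le w$. For $z>1$, Lemma~\ref{lem:HM}(b) gives $0<\hat u\le w$ and
\[-\hat v=\frac{|s|}2-v\le\frac{s^2}{16v}\le\frac j4.\]
As $c\le1$ and $\frac12\le k\le\frac23$, \eqref{eq:Wleft} yields $W\le w(1+\eps j/4)$, which is enough.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
We show that $U^S\le u_{n-1}$. The difference $U^S-u_{n-1}$ tends to $0$ as $t\to0$, since $p\le p_0$ and $S\to+\infty$. As $t\to\infty$ it equals $-2t+p\hat u+O(1)$ by Proposition~\ref{prop:master}, and $p\hat u=O(t^{2/3})$, so it tends to $-\infty$.

Suppose that the difference takes a positive value. It then has a positive maximum. This maximum is not at $z=1$, because $k$, and hence $\dot U^S$, jumps upwards there. At the maximum,
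\[U^S>u_{n-1},\qquad\dot U^S=v_{n-1}\le T,\qquad\Gamma[U^S]\le\Gamma[u_{n-1}].\]
Since $\Gamma[u_{n-1}]\le n$, Proposition~\ref{prop:master} gives
\[\Gamma[u_{n-1}]^2=R_{n-1}[u_{n-1}]+2\Gamma[u_{n-1}]-1\le R_n[u_{n-1}]\le R_n[U^S].\]
On the other hand, Lemma~\ref{lem:sub} gives $\Gamma[u_{n-1}]^2>p^2g^2\ge R_n[U^S]$, a contradiction.

Integrating $U^S\le u_{n-1}$ against $dt/t$ from $0$, we get $P_{n-1}(t)\le F(S(n,t))$ for every $n\ge1$.
\end{proof}

\subsection{The lower bound}

For the lower bound, the corner of $U^S$ at $z=1$ points the wrong way. We therefore first compare $u_n$ with a smoother function. Taking $s=\sigma$, set
\[U^\sigma=\begin{cases}pu&\text{if }z\le1,\\ \frac12n^2(z-1)^2+p\hat u&\text{if }z\ge1.\end{cases}\]
The second expression equals $pu+\frac12n^2(\sqrt z-1)^4$, so $U^\sigma$ is of class $C^3$.

Say that $U$ is a \emph{supersolution} at a point if $\dot U>0$ there, and if either $\Gamma[U]<1$ or $(\Gamma[U]-1)^2\le R_n[U]$. By \eqref{eq:scaled}, the latter condition means that $\Lambda\ge0$ implies $\Lambda^2\le4\widetilde VW$.

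\begin{lem}\label{lem:max}
The function $u_n-U$ has no positive local maximum at a point where $U$ is a $C^2$ supersolution.
\end{lem}

\begin{proof}
At such a point $U<u_n$, $\dot U=v_n<T$ and $\Gamma[U]\ge\Gamma[u_n]\ge1$. Hence
\[(\Gamma[u_n]-1)^2\le(\Gamma[U]-1)^2\le R_n[U]<R_n[u_n],\]
which contradicts \eqref{eq:master}.
\end{proof}

\begin{lem}\label{lem:right}
For $z<1$, both $U^S$ and $U^\sigma$ are supersolutions.
\end{lem}

\begin{proof}
In both cases $s>0$ and $0<k\le\frac12$. For $s=\sigma$, with $\rho=\sqrt z$, we have
\[n^2-T-sp^2=n^2(1-\rho)(1+\rho+\rho^3-3\rho^2)\ge0,\qquad\beta=2-\rho-\frac1\rho\le0.\]
So in both cases \eqref{eq:Wright} gives
\[W\ge w-\beta_+u-2(1-k)\eps uv-k(2-k)\eps^2u^2,\]
where $\beta_+=\max(\beta,0)$ is at most $k\eps s$ and at most $\frac12$. Multiply by $\widetilde V=v+k\eps u$, and note that
\[k\eps uw-\beta_+uv-k\eps\beta_+u^2\ge k\eps u\Big(w-sv-\frac u2\Big)\ge k\eps uv^2.\]
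With $\delta=\eps j$, we obtain
\[\widetilde VW\ge vw-\eps uv^2M',\qquad M'=2-3k+k(4-3k)\delta+k^2(2-k)\delta^2.\]
By \eqref{eq:V},
\[\Lambda=\Theta-\eps vM,\qquad M=2-3k+(2k-l)\delta>0.\]
Assume $\Lambda\ge0$. Then $\delta M\le2gj\le1$, and
\[\Lambda^2\le\Theta\Lambda=4vw-2g\eps v^2M.\]
It is thus enough to have $gM\ge2uM'$. By Lemma~\ref{lem:HM}(c), this follows from $M'\le5M$, which we check in each case.
\begin{itemize}
\item If $s=S$, then $k\le\frac25$ and $l\le2k$, so $M\ge\frac45$ and $\delta\le\frac54$. Hence $M'\le2+\frac75+\frac25<4\le5M$.
\item If $s=\sigma$, then $M=\frac12+\frac34\delta$, so $\delta\le1$. Hence $M'\le\frac12+\frac54+\frac38<\frac52\le5M$.\qedhere
\end{itemize}
\end{proof}

\begin{lem}\label{lem:left}
For $z\ge1$, $U^\sigma$ is a supersolution.
\end{lem}

\begin{proof}
Take $s=\sigma$ and put $r=-s\ge0$. Here
\[c=z^{-1/2}\le1,\qquad\eps r=2(1-c),\qquad\eps=c/p_0\le\tfrac45c.\]
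Define
\begin{gather*}
\Delta_1=\tfrac12\eps v,\qquad\Delta=\Delta_1+\tfrac34\eps^2\hat u=\tfrac12(1-c)+\tfrac12\eps\hat v+\tfrac34\eps^2\hat u,\\
\omega=1-\Delta-\Delta_1=c-\eps\hat v-\tfrac34\eps^2\hat u,\qquad\kappa=\frac1{v^2}\Big(\frac{r^2}{4c}+\hat u\Big).
\end{gather*}
We use the notation of \eqref{eq:Wleft}. Since $n^2z(z-1)/p^2=r(1+c)/(4c)$, we have
\[\widetilde V=v+\frac{\eps r^2}{8c}+\frac{\eps\hat u}2=v(1+\Delta_1\kappa)>0.\]
The derivative of $\hat V$ is $p^3(\Theta-\frac12+\frac32\eps\hat v+\frac14\eps^2\hat u)$, and that of $n^2z(z-1)$ is $2n^2z(z-1)+\frac12cp^3$. Together with \eqref{eq:Wleft} and $\omega\le1$, this gives
\[\Lambda=\Theta-\Delta,\qquad W=\omega\hat u+\hat v^2\ge\omega w.\]

We claim that $\kappa\omega\ge\Delta$. By Lemma~\ref{lem:HM}(b), $\hat u>0$ and $\hat u+\hat v^2\le\frac14$. Thus $\hat v+\hat u\le\frac12$ and $\frac12|\hat v|+\hat u\le\frac12$, so that
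\[\omega\ge c-\frac\eps2\ge\frac35c,\qquad\Delta\le\frac{1-c}2+\frac\eps2\le\frac12-\frac c{10}.\]
Moreover $v^2\le u=r^2/4+\hat u$ and $u\ge r\sqrt{\hat u}$, so
\[c\kappa\ge1-(1-c)\frac{\hat u}u=1-\frac{\eps r\hat u}{2u}\ge1-\frac{\eps\sqrt{\hat u}}2\ge1-\frac c5.\]
Hence $\kappa\omega\ge\frac35(1-\frac c5)\ge\frac12-\frac c{10}\ge\Delta$, as claimed.

Now assume $\Lambda\ge0$. Since $\Theta\le1$, we have $\Lambda\le\Theta(1-\Delta)$, and therefore
\[\Lambda^2\le4vw(1-\Delta)(1-\Delta_1)=4vw(\omega+\Delta_1\Delta)\le4vw\,\omega(1+\Delta_1\kappa)\le4\widetilde VW.\qedhere\]
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
For $s\le0$ we have
\begin{equation}\label{eq:leftF}
-\log F(s)=-\log F(0)+\frac{|s|^3}{12}+\int_s^0\hat u\ \ge\ \frac{|s|^3}{12}.
\end{equation}
This gives $F(S(0,t))\le e^{-t^2}=P_0(t)$, which is the case $n=0$.

Let $n\ge1$. The difference $u_n-U^\sigma$ tends to $0$ as $t\to0$. As $t\to\infty$ it equals $-p\hat u+o(1)$, so its upper limit is nonpositive. By Lemmas~\ref{lem:max}, \ref{lem:right} and~\ref{lem:left}, we get $u_n\le U^\sigma$ for all $t$.

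At $z=1$ we have $U^\sigma=U^S=p_0u(0)$. So $u_n-U^S$ is nonpositive at $z=1$, and it tends to $0$ as $t\to0$. By Lemmas~\ref{lem:max} and~\ref{lem:right}, $u_n\le U^S$ for $z\le1$. Integrating gives $P_n(t)\ge F(S(n,t))$ for $z\le1$.

For $z>1$, we integrate $u_n\le U^S$ up to $z=1$, and $u_n\le U^\sigma$ afterwards. This gives
\[-\log P_n(t)\le-\log F(0)+J(n,t)+\int_\sigma^0\hat u.\]
Since $J=|S|^3/12$, $S\le\sigma$ and $\hat u>0$, the right-hand side is at most $-\log F(S)$ by \eqref{eq:leftF}.
\end{proof}

\section{Additional results}\label{sec:additional}

\subsection{The Poissonized coupling}

\begin{lem}\label{lem:Psi}
For all $t>0$ and $s\in\mathbb R$,
\[2t+t^{1/3}s\ \le\ \Psi_t(s)\ \le\ 2t+t^{1/3}s+\frac{s^2}{8t^{1/3}}.\]
\end{lem}

\begin{proof}
By scaling, we may take $t=1$. The upper bound is then $2(1+s/4)^2$. Writing $y=2a$, it suffices to show that
\begin{equation}\label{eq:Sbounds}
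4(\sqrt a-1)\le S(2a,1)\le2(a-1)\qquad\text{for }a\ge0.
\end{equation}
Indeed, if $\Psi_1(s)>0$ we apply this with $2a=\Psi_1(s)$. If $\Psi_1(s)=0$, then $s\le S(0,1)\le-2$ and the claim is clear.

The three terms of \eqref{eq:Sbounds} vanish at $a=1$. For $a\ge1$, we compare the derivatives of their powers $3/2$. This reduces \eqref{eq:Sbounds} to
\[2\sqrt{(\sqrt a-1)/a}\le\arccosh a\le\sqrt{2(a-1)}.\]
These follow from $2\tanh\frac\xi2\le\xi\le2\sinh\frac\xi2$ with $\xi=\arccosh a$, and from $\frac{a-1}{a+1}\ge\frac{\sqrt a-1}a$.

For $a\le1$, we compare the derivatives of the cubes. It is enough to show that
\[\tfrac12(1-a)^2\le1-a+a\log a\le2(1-\sqrt a)^2.\]
These three functions vanish at $a=1$ together with their derivatives, and their second derivatives satisfy $1\le a^{-1}\le a^{-3/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:coupling}]
Realize $L(t)$ as the least $n$ such that $P_n(t)\ge F(\chi)$. By Theorem~\ref{thm:main}, $\Psi_t(\chi)\le n$ implies $L(t)\le n$, and $L(t)\le n$ implies $\Psi_t(\chi)\le n+1$. Thus $|L(t)-\Psi_t(\chi)|\le1$, and Lemma~\ref{lem:Psi} gives the rest.
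\end{proof}

\subsection{Tails and mean}

The sequence $(L_N)$ is stochastically increasing. Let $\Pi$ be a Poisson variable with integer mean $N$. Then $N$ is a median of $\Pi$ \cite{Choi}, so
\begin{equation}\label{eq:median}
\PP(L_N>n)\le2\,\PP(L(\sqrt N)>n),\qquad\PP(L_N<n)\le2\,\PP(L(\sqrt N)<n).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:explicit}]
For $s>0$ we have the standard bound $\Ai(s)^2\le e^{-\frac43s^{3/2}}/(4\pi\sqrt s)$. By convexity of $s^{3/2}$, it gives
\[1-F(s)\le\int_0^\infty a\Ai(s+a)^2\,da\le\frac{e^{-\frac43s^{3/2}}}{16\pi s^{3/2}}.\]
The tail bounds now follow from Theorem~\ref{thm:main}, \eqref{eq:leftF} and \eqref{eq:median}.

For the mean, we use the inequality $\EE L_m-\EE L_{m-1}\le m^{-1/2}$ of \cite{VK85,Pilpel}. It gives $0\le\EE L_m-\EE L_{m'}\le2\sqrt m-2\sqrt{m'}$ for $m\ge m'$. Hence
\begin{align*}
\EE L(\sqrt N)-\EE L_N&\le\frac{\EE(\Pi-N)_+}{\sqrt N}\le\frac12,\\
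\EE L_N-\EE L(\sqrt N)&\le\frac{2\,\EE(N-\Pi)_+}{\sqrt N}\le1.
\end{align*}
We conclude by taking expectations in Corollary~\ref{cor:coupling}.
\end{proof}

\subsection{Optimality of the shifts}\label{sec:optimal}

Fix $n\ge0$ and $0<a<1$. As $t\to\infty$, the argument of Proposition~\ref{prop:master} gives $-\log P_n(t)=t^2-2nt+O(\log t)$. On the other hand, \eqref{eq:leftF} gives
\[-\log F(S(n+a,t))=t^2-2(n+a)t+O(\log t).\]
So $F(S(n+a,t))>P_n(t)$ for large $t$.

As $t\to0$, we have $1-P_n(t)=t^{2(n+1)+o(1)}$, while $1-F(S(n+a,t))=t^{2(n+a)+o(1)}$. So $F(S(n+a,t))<P_n(t)$ for small $t$. Thus $n+a$ can replace neither $n$ nor $n+1$ in Theorem~\ref{thm:main}.

\section{Uniform permutations}\label{sec:uniform}

In this section we prove Theorem~\ref{thm:uniform}. We fix $N\ge1$ and write $\tau=\sqrt N$. As in Johansson's de-Poissonization lemma \cite{Joh}, we rely on the monotonicity in $m$ of $a_m=\PP(L_m\le n)$. The version below avoids the logarithmic loss of that lemma.

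\begin{lem}\label{lem:depoisson}
Let $n\ge0$ and $\lambda\ge1$. For $t=\tau+\lambda+1$,
\[\PP(L_N\le n)\ge P_n(t)-e^{-\lambda}\big(P_n(t-1)-P_n(t)\big).\]
For $t=\tau-\lambda-1>0$,
\[\PP(L_N\le n)\le P_n(t)+e^{-\lambda}\big(P_n(t)-P_n(t+1)\big).\]
\end{lem}

\begin{proof}
Let $\varphi(t)=e^{-t^2}t^{2N}$. Every term of the series
\[\frac{P_n(t)-a_N}{\varphi(t)}=\sum_{m\ge0}(a_m-a_N)\frac{t^{2(m-N)}}{m!}\]
is nonincreasing in $t$, and so is its sum. Moreover $(\log\varphi)'=2(\tau-t)(\tau+t)/t$.

In the first case, $\rho=\varphi(t)/\varphi(t-1)$ is at most $e^{-2\lambda}$, and
\[P_n(t)-a_N\le\rho\,(P_n(t-1)-a_N).\]
In the second case, $\rho=\varphi(t)/\varphi(t+1)$ is at most $e^{-2\lambda}$, and
\[P_n(t)-a_N\ge\rho\,(P_n(t+1)-a_N).\]
We solve for $a_N$, and use that $P_n$ is nonincreasing and that $\rho/(1-\rho)\le e^{-\lambda}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
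Let $\eta=\tau^{-1/3}\le1$. For $s\in\mathbb R$, let $h=1+\eta s^2$. We will find integers $n_\pm=2\tau+\tau^{1/3}s+O(h)$ such that
\begin{equation}\label{eq:goal}
\PP(L_N\le n_-)\le F(s)\le\PP(L_N\le n_+),
\end{equation}
all implied constants being absolute. This is enough. Indeed, realize $L_N$ as the least $n$ such that $\PP(L_N\le n)\ge F(\chi)$. Then $n_-<L_N\le n_+$ when $\chi=s$, except for finitely many values of $s$.

\emph{Choice of constants.} The proof of Lemma~\ref{lem:S} does not use that $n$ is an integer. With the scaling relation, it shows that $S(\cdot,1)$ is of class $C^1$ on $(0,\infty)$. So there is an absolute $B\ge1$ such that
\begin{equation}\label{eq:lip}
|\partial_yS|+|\partial_tS|\le B\eta\qquad\text{for }y\in[\tau,3\tau],\ t\in[\tau/2,3\tau/2].
\end{equation}
Next, $(\log F')'=u-1/j=O(1+s^2)$ by the asymptotics of $q$. So $\log F'$ varies by $O(h)$ on $[s-3B\eta,s+3B\eta]$. Hence there is an absolute $A\ge1$ such that, with $\lambda=Ah$,
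\begin{equation}\label{eq:reg}
F(s+3B\eta)-F(s-3B\eta)\le e^\lambda\min\big(F(s+\eta)-F(s),\,F(s)-F(s-\eta)\big).
\end{equation}
Finally, we take an absolute $\gamma>0$ small enough and an absolute $N_0$ large enough, as specified in the first case below.

\emph{First case: $N\ge N_0$ and $|s|\le\gamma\tau^{2/3}$.} Set
\[t_\pm=\tau\pm(\lambda+1),\qquad n_+=\lceil\Psi_{t_+}(s+\eta)\rceil,\qquad n_-=\lfloor\Psi_{t_-}(s-\eta)\rfloor-1.\]
Since $h\le1+\gamma^2\tau$, we can ensure that $t_\pm\in[\tau/2,3\tau/2]$. Then $|t_\pm^{1/3}-\tau^{1/3}|\,|s|=O(h)$, and Lemma~\ref{lem:Psi} gives $n_\pm=2\tau+\tau^{1/3}s+O(h)$. We can therefore also ensure that $n_\pm\in[\tau+2,3\tau-2]$.

By Theorem~\ref{thm:main} and \eqref{eq:lip},
\[P_{n_+}(t_+)\ge F(s+\eta),\qquad P_{n_+}(t_+-1)\le F\big(S(n_++1,t_+-1)\big)\le F(s+3B\eta).\]
Lemma~\ref{lem:depoisson} and \eqref{eq:reg} give
\[\PP(L_N\le n_+)\ge F(s+\eta)-e^{-\lambda}\big(F(s+3B\eta)-F(s+\eta)\big)\ge F(s).\]
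In the same way, $P_{n_-}(t_-)\le F(s-\eta)$ and $P_{n_-}(t_-+1)\ge F(s-3B\eta)$, so
\[\PP(L_N\le n_-)\le F(s-\eta)+e^{-\lambda}\big(F(s-\eta)-F(s-3B\eta)\big)\le F(s).\]

\emph{Second case: $N<N_0$ or $|s|>\gamma\tau^{2/3}$.} Now $\tau+\tau^{1/3}|s|=O(h)$, so any integers $n_\pm=O(h)$ satisfying \eqref{eq:goal} will do. We take $n_-=-1$.

The function $F'/(1-F)$ is positive and tends to $+\infty$ at $+\infty$, so it is bounded below on $[0,\infty)$. Hence there is an absolute $s_0>0$ with $1-F(|s|+s_0)\le\frac12(1-F(s))$. We take $n_+=\lceil\Psi_\tau(|s|+s_0)\rceil$, which is $O(h)$ by Lemma~\ref{lem:Psi}. By \eqref{eq:median} and Theorem~\ref{thm:main},
\[\PP(L_N>n_+)\le2\big(1-F(|s|+s_0)\big)\le1-F(s).\qedhere\]
\end{proof}

\end{document}
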